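\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{sectsty}
\usepackage[a4paper, left=2.7cm, right=2.7cm, top=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\sectionfont{\normalsize\centering}
\subsectionfont{\footnotesize\centering}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}
\begin{center}
\textbf{\textsf{Windings, linking and the shortest orbits of dynamically convex Reeb flows}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
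\end{center}

{\small \textbf{Abstract:}
A question going back to [H. Hofer, K. Wysocki, E. Zehnder, Ann. of Math. 148:197 (1998)] asks whether a shortest closed orbit of a convex, or more generally dynamically convex, Reeb flow on the $3$-sphere must bound a disc-like global surface of section. The convex case was settled by Abbondandolo, Edtmair and Kang. We answer the question affirmatively for all dynamically convex contact forms, without any non-degeneracy assumption.

It follows that on a dynamically convex domain in $\R^4$ the Hofer--Zehnder capacity, the first ECH capacity and the cylindrical capacity all equal the least action of a closed characteristic, and that this least action is monotone under symplectic embeddings.

The proof computes linking numbers of distinct orbits from the windings of individual curves. This yields a Riemann surface spanning a given orbit, on which we solve a scalar Cauchy--Riemann equation to find a shorter orbit.}

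\section{Introduction}
A divergence-free field on $S^3$ can be described by a vector potential, that is, by a $1$-form $\lambda$, and its helicity is then $\int_{S^3}\lambda\wedge d\lambda$. If the helicity density $\lambda\wedge d\lambda$ has no zeros, $\lambda$ is a contact form and the field lines are the orbits of the Reeb field $R$, which is determined by
\begin{gather}
\nonumber
\iota_Rd\lambda=0,\qquad \lambda(R)=1.
\end{gather}
The period of a closed orbit $x$ equals its action $\A(x):=\int_x\lambda$, which is also the flux of the field through any surface spanning $x$. We are interested in the closed orbits which realise
\begin{gather}
\nonumber
\A_{\min}(\lambda):=\min\{\A(x)\mid x\text{ is a closed orbit of }R\}.
\end{gather}

Hofer, Wysocki and Zehnder \cite{HWZ98} singled out the dynamically convex contact forms, a class which includes all strictly convex energy levels in $\R^4$. They proved that such a flow has a closed orbit which bounds a disc-like global surface of section. Hryniewicz \cite{Hry14} showed that the orbits with this property are precisely the \emph{Hopf orbits}, i.e.\ the unknotted ones with self-linking number $-1$. The following question originates in \cite{HWZ98}; we take its formulation from Edtmair \cite[Section 1]{Edt24}.
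\begin{center}
\textit{Is a closed orbit of least action of a (dynamically) convex Reeb flow necessarily a Hopf orbit?}
\end{center}
The question matters for symplectic embedding problems, because the cylindrical capacity of a dynamically convex domain is the least action of a Hopf orbit \cite{Edt24}.

For convex energy levels a positive answer was obtained under a curvature pinching condition by Hainz and Hamenst\"adt \cite{HH11}, and in general by Abbondandolo, Edtmair and Kang \cite{AEK24}. See Chaidez and Tanny \cite{CT26} for further results on convex domains with symmetry. The proof in \cite{AEK24} relies on Clarke's dual action principle and hence on genuine convexity, whereas Chaidez and Edtmair \cite{CE22} showed that there are dynamically convex forms which do not come from any convex domain. For dynamically convex forms, Hryniewicz, Salom\~ao and Siefring \cite{HSS25} recently excluded certain transverse knot types as closed orbits. To the best of our knowledge the above question has remained open in this class, and the goal of this paper is to answer it.

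Our first ingredient resembles an idea from Gerner's study of surface helicity \cite[Section 2.2]{Ger24}. On a toroidal surface the linking of \emph{distinct} field lines is determined by the poloidal and toroidal windings of \emph{individual} field lines, and the formula has no correction term if the toroidal reference curve bounds a surface outside the torus. A Reeb flow need not have invariant tori, but the Nielsen--Thurston model of a closed orbit does. By evaluating windings on such a torus we obtain the identity (\ref{E:key}). It converts dynamical convexity, which concerns one orbit at a time, into information about linking, and shows that every closed orbit is a quasipositive braid.

The second ingredient is analytic. A quasipositive braid bounds a Riemann surface, and we use the Riemann--Roch theorem on this surface to construct solutions of Floer's equation which run from the given orbit to orbits of smaller action. Describing pseudo-holomorphic multisections by polynomials is an idea of Siebert and Tian \cite{ST02}, and the monotonicity of linking numbers along Floer's equation is familiar from braid Floer homology \cite{BGVW15}.
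\newline
\newline
\textbf{Outline of the paper:} Section \ref{S2} contains the statements. The answer to the above question is given in Section \ref{SS21}, its consequences for symplectic capacities in Section \ref{SS22}, and the analytic result, which requires no convexity, in Section \ref{SS23}. The proofs are in Section \ref{S3}. A lemma on pseudo-Anosov maps is proved in Appendix \ref{SA}.

\section{Main results}
\label{S2}
\textbf{Notation:} All contact forms are smooth and $S^3$ is oriented by $\lambda\wedge d\lambda$. Closed orbits are simply covered and oriented by the flow. We write $\lk$ for the linking number. The self-linking number $\slk(x)$ is the linking number of $x$ with its push-off along a global frame of $\ker\lambda$. By $\rho(x)$ we denote the rotation number of the linearised flow along $x$ with respect to such a frame, measured in full turns per period. For a path $u$ in $\CC\setminus\{0\}$, $\wind(u)$ is the total change of its argument divided by $2\pi$.

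\subsection{Orbits of least action}
\label{SS21}
\begin{defn}[Dynamical convexity]
A contact form on $S^3$ is \textit{dynamically convex} if $\rho(x)>1$ for every closed Reeb orbit $x$.
\end{defn}
This is equivalent to the usual requirement that all Conley--Zehnder indices be at least $3$, see \cite[Section 2.1]{FH}.
\begin{thm}[Shortest orbits are Hopf orbits]
\label{T:main}
Let $\lambda$ be a dynamically convex contact form on $S^3$ and let $x$ be any closed Reeb orbit with $\A(x)=\A_{\min}(\lambda)$. Then $x$ is unknotted, $\slk(x)=-1$ and $\rho(x)\leq 2$. In particular, $x$ bounds a disc-like global surface of section.
\end{thm}

\subsection{Symplectic capacities}
\label{SS22}
By a star-shaped domain we mean a compact domain $W\subset\R^4$ whose boundary is smooth and transverse to the radial field. The standard Liouville form restricts to a contact form on $\partial W$. We write $\A_{\min}(W)$ for its least action, and call $W$ dynamically convex if this form is. Capacities are normalised to take the value $\pi$ on the unit ball and on the unit cylinder. The largest of them is the cylindrical capacity $c_Z$.
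\begin{cor}[Equality of capacities]
\label{C:cap}
Let $W\subset\R^4$ be a dynamically convex domain. Then $c_Z(W)=\A_{\min}(W)$, and every normalised capacity $c$ with $c(W)\geq\A_{\min}(W)$ takes this value. This applies to the Hofer--Zehnder capacity, the symplectic homology capacity and the first Ekeland--Hofer, Gutt--Hutchings and ECH capacities.
\end{cor}
\begin{cor}[Monotonicity of the least action]
\label{C:mon}
If a star-shaped domain $W'$ embeds symplectically into a dynamically convex domain $W$, then $\A_{\min}(W')\leq\A_{\min}(W)$. In particular, if $\lambda$ and $e^h\lambda$ are both dynamically convex, then
\begin{gather}
\nonumber
\left|\log\A_{\min}(e^h\lambda)-\log\A_{\min}(\lambda)\right|\leq\max_{S^3}|h|.
\end{gather}
\end{cor}

\subsection{Descent from quasipositive orbits}
\label{SS23}
Let $D\subset\CC$ be the open unit disc and let $T:=\overline D\times\R/\Z$, with coordinates $z=re^{i\phi}$ and $t$.
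\begin{defn}[Disc flows]
\label{D:disc}
A \textit{disc flow} consists of a smooth vector field $\partial_t+X$ on $T$, with $X$ tangent to the discs $\{t=\text{const}\}$ and to $\partial T$, and a smooth $1$-form $\lambda$ on $T$, such that
\begin{enumerate}
\item $\iota_{\partial_t+X}d\lambda=0$, $d\lambda$ is a positive area form on each open disc, and $d\lambda$ vanishes at every point of $\partial T$;
\item $d\phi(X)>0$ on $\partial T$;
\item $\lambda|_{\partial T}$ is cohomologous to $\frac{a_0}{2\pi}d\phi$, where $a_0>0$ is the $d\lambda$-area of a disc.
\end{enumerate}
\end{defn}
The last condition can always be arranged by adding a multiple of $dt$ to $\lambda$. By an \textit{orbit} of a disc flow we mean a closed orbit in the interior of $T$. It is a closed braid with strands $x_1(t),\dots,x_N(t)$, $0\leq t\leq1$, and $N=\deg(x)$ is its \textit{degree}. We set $\A(x):=\int_x\lambda$ and
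\begin{gather}
\label{E:lk}
\lk(x,y):=\sum_{j,k}\wind(x_j-y_k),\qquad e(x):=\sum_{j\neq k}\wind(x_j-x_k).
\end{gather}
Thus $e(x)$ is the exponent sum of the braid. Further, $\tau(x)$ denotes the rotation number per period of the linearised flow with respect to the constant frame of $\CC$.

A closed braid is \textit{quasipositive} if it is the closure of a product of conjugates of positive half twists; the braid with one strand is the empty product. A quasipositive orbit satisfies $e(x)=N-1+2g$ for an integer $g\geq0$, since its permutation is an $N$-cycle and a product of $e(x)$ transpositions.
\begin{thm}[Descent]
\label{T:descent}
Let $x$ be a quasipositive orbit of degree $N$ of a disc flow, with $e(x)=N-1+2g$. Suppose that $m$ is an integer with $2g\leq m<\tau(x)+e(x)$. Then there are an integer $j\geq0$ and orbits $\alpha_1,\dots,\alpha_l$ ($l\geq0$, repetitions allowed) of total degree at most $N$ such that
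\begin{gather}
\label{E:descent}
\sum_{k=1}^l\A(\alpha_k)+ja_0<\A(x),\qquad \sum_{k=1}^l\lk(\alpha_k,y)+j\deg(y)\leq\lk(x,y)
\end{gather}
for every orbit $y\notin\{x,\alpha_1,\dots,\alpha_l\}$. If $m\geq1$, they can be chosen with $l+j\geq1$.
\end{thm}
\noindent\textbf{Open Problems:}
\begin{enumerate}
\item Theorem \ref{T:main} shows that a shortest orbit has Conley--Zehnder index $3$ or $4$. Is it always $3$, as in the strictly convex case?
\item Is the ratio of $\A_{\min}(\lambda)^2$ to the helicity bounded among dynamically convex forms? By \cite{ABHS18} it can be arbitrarily close to $2$.
\end{enumerate}

\section{Proofs of main results}
\label{S3}
\subsection{Proof of Theorem \ref{T:main}}
Here we take Theorem \ref{T:descent} for granted. Its proof in Section \ref{SS33} does not use this subsection.

Let $\lambda$ be dynamically convex. By \cite[Theorem 1.3]{HWZ98} and \cite[Theorems 1.7 and 1.8]{Hry14} there is a Hopf orbit, every Hopf orbit bounds a disc-like global surface of section, and the fixed points of the return map, of which there is at least one, are again Hopf orbits. We may therefore define the \textit{height} of a closed orbit $x$ as the positive integer
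\begin{gather}
\nonumber
\operatorname{ht}(x):=\min\{\lk(x,B)\mid B\neq x\text{ is a Hopf orbit}\}.
\end{gather}
\begin{lem}
\label{L:coord}
Let $B$ be a Hopf orbit. Up to reparametrisation, the Reeb flow on $S^3\setminus B$ is the interior of a disc flow with $a_0=\A(B)$, with the same actions and linking numbers. Every closed orbit $x\neq B$ satisfies
\begin{gather}
\label{E:frames}
\deg(x)=\lk(x,B),\qquad \rho(x)=\tau(x)+\deg(x),\qquad \slk(x)=e(x)-\deg(x).
\end{gather}
\end{lem}
\begin{proof}[Proof of Lemma \ref{L:coord}]
By \cite[Proposition 2.8]{FH} one can blow up $B$. That is, there is a smooth map $\Psi:T\to S^3$ with the following properties: it restricts to an orientation preserving diffeomorphism from the interior onto $S^3\setminus B$; $\Psi(\cdot,0)$ parametrises a global surface of section with boundary $B$; and the pulled back Reeb field extends smoothly to $T$, tangent to $\partial T$ and positively transverse to all discs. We rescale this field to $\partial_t+X$ and write $\lambda$ for $\Psi^*\lambda$. Along $\partial T$ the image of $d\Psi$ has dimension at most $2$ and contains $R$, so $d\lambda$ vanishes there.

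After composing with a twist $(z,t)\mapsto(e^{2\pi ikt}z,t)$, the $t$-circles of $\partial T$ map to $B$ with degree zero. Then the third condition of Definition \ref{D:disc} holds with $a_0=\A(B)$. Also, the $t$-circles near $\partial T$ are meridians of $B$, so that (\ref{E:lk}) computes linking numbers in $S^3$. Since $\lambda(\partial_t+X)>0$ on $\partial T$, the angle $\phi$ increases along every boundary trajectory of a sufficiently large length $L$. Replacing $\phi$ on $\partial T$ by its average over the flow times $[0,L]$, and extending this change of coordinates to $T$, gives the second condition.

The constant frame of $\CC$ and a global frame of $\ker\lambda$ both trivialise the normal bundle of the flow on the open solid torus. Along $x$ they therefore differ by $k\deg(x)$ turns, for a fixed $k\in\Z$. The push-off of $x$ along the constant frame links $x$ exactly $e(x)$ times. Hence $\rho-\tau=e-\slk=k\deg$. A fixed point of the return map has $e=0$ and $\slk=-1$, so $k=1$.
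\end{proof}
We call an orbit $y\neq x$ a \textit{negative partner} of $x$ if $\lk(x,y)<0$.
\begin{lem}
\label{L:partner}
Consider a disc flow and let $N\geq1$. Suppose that no orbit of degree less than $N$ has a negative partner, and that every orbit of degree $N$ which has one is quasipositive and satisfies $\tau>1-N$. Then no orbit of degree $N$ has a negative partner.
\end{lem}
\begin{proof}[Proof of Lemma \ref{L:partner}]
For an orbit $y$ let $\mathcal X(y)$ be the set of its negative partners of degree $N$, and suppose that it is not empty. Then $\deg(y)\geq N$.

We first show that $\mathcal X(y)$ is compact. Let $x_n\in\mathcal X(y)$ converge to an $N$-periodic trajectory $x_\infty$ in $T$. If $x_\infty$ is disjoint from $y$, it links $y$ negatively. It then neither lies in $\partial T$ nor covers an orbit of lower degree, so $x_\infty\in\mathcal X(y)$. Otherwise $x_\infty=y$ and $\deg(y)=N$, so that $y$ is quasipositive. The normalised differences $x_n-y$ then subconverge to a non-zero $N$-periodic solution of the linearised equation. For large $n$ in this subsequence we get $\tau(y)=\lk(x_n,y)-e(y)<1-N$, a contradiction.

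Choose $x\in\mathcal X(y)$ of least action. If $\deg(y)=N$ and $\A(y)<\A(x)$, we replace the pair $(x,y)$ by $(y',x)$, where $y'\in\mathcal X(x)$ has least action. We may thus assume that $y$ is not an orbit of degree $N$ with action less than $\A(x)$. Now apply Theorem \ref{T:descent} to $x$ with $m=2g=e(x)+1-N$. By our choice none of the $\alpha_k$ equals $y$. By the second inequality in (\ref{E:descent}) one of them is a negative partner of $y$. It must have degree $N$, so $l=1$, and the first inequality contradicts the choice of $x$.
\end{proof}
\begin{lem}
\label{L:pair}
In the disc flow of Lemma \ref{L:coord}, any two distinct $n$-periodic interior trajectories $b,b':\R\to D$ satisfy $\wind\left((b-b')|_{[0,n]}\right)\geq-n$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{L:pair}]
Pass to the $n$-fold cover of $T$, rescale $t$ to have period $1$, apply the twist $(z,t)\mapsto(e^{2\pi int}z,t)$ and add a suitable multiple of $dt$ to $\lambda$. This gives a disc flow whose orbits of degree $1$ are the $n$-periodic trajectories of the original one. By (\ref{E:frames}), one which covers the Reeb orbit $x$ has rotation number $n\rho(x)/\deg(x)>0$. The twist adds $n$ to the winding of $b-b'$. The claim is thus Lemma \ref{L:partner} with $N=1$.
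\end{proof}

We next recall the Nielsen--Thurston model of a closed braid $x\subset T$ which is a knot, see \cite{Boy94}. The exterior of $x$ in $T$ is cut along nested tori into pieces; there are no pieces if $\deg(x)=1$. Each piece is the mapping torus of a map of a disc with $k\geq2$ holes. This map permutes the holes cyclically and is either a rotation or pseudo-Anosov. By the \textit{model orbits} of $x$ we mean the central orbits of the rotation pieces and the interior closed orbits of the pseudo-Anosov pieces.

We use the persistence theorem of Asimov and Franks \cite{AF83}, see also \cite{Hall91,Boy94}, in the following form.
\begin{itemize}
\item[(P)] \textit{Let $x$ be an orbit of a disc flow. Let $Z$ be a model orbit of $x$, or the union of two model orbits in the same pseudo-Anosov piece. Then there is a union $Z'$ of orbits of the disc flow such that $(x,Z')$ and $(x,Z)$ are isotopic as closed braids.}
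\end{itemize}
The hypotheses of that theorem hold because each point of a model orbit is a fixed point of non-zero index of the iterate given by its period, is alone in its Nielsen class, and is not Nielsen related to the boundary. In a pseudo-Anosov piece the last two properties hold for all iterates \cite{JG93}.
\begin{lem}
\label{L:norm}
Let $x$ be a closed braid of degree $N$ which is a knot, and suppose that $\lk(x,z)\geq0$ for all its model orbits $z$. Then $x$ is quasipositive. If in addition $e(x)=N-1$, then $x$ is unknotted.
\end{lem}
\begin{proof}[Proof of Lemma \ref{L:norm}]
We may assume $N\geq2$. On the exterior of $x$ in $T$ consider the cohomology classes $u:=\lk(x,\cdot)$ and $\deg$, and the Thurston norm $\|\cdot\|$, which is additive over the pieces \cite{Thu86,EN85}. On a rotation piece it is a multiple of the absolute value of a class on the central orbit. On a pseudo-Anosov piece it is linear on the cone of classes which are non-negative on all interior closed orbits, since this is the closure of a fibred cone \cite{Fri79}. Our hypothesis therefore gives
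\begin{gather}
\nonumber
\|u+jN\deg\|=\|u\|+jN\|\deg\|=\|u\|+jN(N-1)\quad\text{for all }j\geq0.
\end{gather}
The twist $(z,t)\mapsto(e^{2\pi ijt}z,t)$ takes $u+jN\deg$ to the linking class of the twisted braid. For large $j$ this is a positive braid with $e(x)+jN(N-1)$ crossings, and its standard Seifert surface shows that the left hand side is at most this number. Hence $\|u\|\leq e(x)$.

Let $F$ be an incompressible norm minimising surface dual to $u$, without closed components and with coherently oriented boundary. Its boundary consists of $N$ of the $t$-circles of $\partial T$ and one longitude of $x$. By the theorem of Roussarie and Thurston \cite[Theorem 4]{Thu86} we may assume that the only tangencies of $F$ with the discs are saddles, at distinct levels. There are $-\chi(F)\leq e(x)$ of them.

We conclude as in \cite{Ben83}. A regular level of $F$ contains no closed curve. Indeed, $u$ would vanish on such a curve, so it would enclose no strand and would bound a disc in $F$, which would contain a tangency of positive index. Each regular level thus consists of $N$ arcs joining $\partial T$ to the $N$ strands, and passing a saddle changes this arc system by a half twist. So $x$ is the closure of a product of at most $e(x)$ conjugates of positive or negative half twists. As the exponent sum is $e(x)$, there are exactly $e(x)$ factors and all are positive. Finally, capping off $F$ with $N$ discs gives a Seifert surface for $x$ of Euler characteristic $N-e(x)$, which is a disc if $e(x)=N-1$.
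\end{proof}
\begin{lem}
\label{L:QP}
Let $x$ be a closed Reeb orbit and $B\neq x$ a Hopf orbit with $\lk(x,B)=\operatorname{ht}(x)=N$. Suppose that no closed Reeb orbit of height less than $N$ has a negative partner. Then $x$ is quasipositive in the disc flow of $B$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{L:QP}]
We may assume $N\geq2$, and we verify the hypothesis of Lemma \ref{L:norm}. Note that orbits of degree less than $N$ have no negative partner.

Let $V$ be the solid torus formed by the innermost piece and the neighbourhood of $x$; if there is only one piece, $V=T$. The core of $V$ is a closed braid $x_0$ of degree $N_0=N/k<N$, where $k$ is the number of holes of that piece. We set $s_0:=e(x_0)-N_0$.
\newline
\newline
\underline{Step 1:} We deal with the outer pieces. The map of the innermost piece has an interior fixed point: the centre if it is a rotation, and by Brouwer's theorem for area preserving maps if it is pseudo-Anosov. By (P), the braid $x_0$ is realised by an orbit, which has no negative partner. Applying (P) to this orbit gives $\lk(x_0,z)\geq0$ for all model orbits $z$ of $x_0$. These are the model orbits of $x$ outside $V$, and for them $\lk(x,z)=k\lk(x_0,z)\geq0$. Moreover, Lemma \ref{L:norm} shows that
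\begin{gather}
\label{E:core}
s_0\geq-1,\quad\text{and }x_0\text{ is unknotted if }s_0=-1.
\end{gather}
If the innermost piece is a rotation piece, its central orbit has degree $N_0<N$. By (P) it links $x$ non-negatively, and we are done. So let this piece be pseudo-Anosov from now on.
\newline
\newline
\underline{Step 2:} We express $\lk(x,z)$ through windings. As in \cite[Section 2.2]{Ger24} we choose the toroidal direction on $\partial V$ to be that of a curve which bounds a surface outside $V$ in $S^3$, and we write $V=\overline D\times\R/\Z$ accordingly. Linking numbers of closed braids in $V$ are then given by (\ref{E:lk}) in these coordinates, with no correction term. Let $d(z)=\deg(z)/N_0$ be the toroidal winding of $z\subset V$.

Let $a_1,a_2,\dots$ be the interior singular orbits, with $p_i\geq3$ prongs. Let $p\geq1$ and $\ell\geq1$ be the numbers of prongs at $x$ and at $\partial V$. The Poincar\'e--Hopf formula reads
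\begin{gather}
\label{E:PH}
(2-p)k-\sum_i(p_i-2)d(a_i)=2+\ell.
\end{gather}
Hence $p=1$ and $d(a_i)<k$, i.e.\ $\deg(a_i)<N$. By (P), each $a_i$ links non-negatively with $x$ and with every other model orbit in $V$.

For a loop $z$ in the complement of $x$ and the $a_i$ in $V$, let $\tau_V(z)\in\frac12\Z$ be the number of turns which the stable line field makes along $z$. This is a cohomology class. Evaluating it on small circles around the strands we find, for some $n\in\Z$,
\begin{gather}
\nonumber
2\tau_V=\lk(x,\cdot)-\sum_i(p_i-2)\lk(a_i,\cdot)-n\,d.
\end{gather}
To determine $n$ we evaluate on a single closed curve which follows a prong on a torus parallel to $\partial V$. Let $P$ and $Q>0$ be its poloidal and toroidal windings and set $c:=P/Q$. Along this curve the line field is transverse to the torus, so it makes $P$ turns. The curve also winds $P$ times around every strand inside the torus. By (\ref{E:PH}) we get $2P=(2+\ell)P-nQ$, that is, $n=\ell c$. Thus every regular model orbit $z\subset V$ satisfies
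\begin{gather}
\label{E:key}
\lk(x,z)=\sum_i(p_i-2)\lk(a_i,z)+2\tau_V(z)+\ell c\,d(z)\ \geq\ 2\tau_V(z)+\ell c\,d(z).
\end{gather}
\underline{Step 3:} We show that $\tau_V(z)\geq s_0d(z)$. Let $\tau_T(z)$ be the number of turns of the line field with respect to the constant frame of $T$. Along $x_0$ this frame makes $e(x_0)$ turns relative to the frame of $V$. So $\tau_V(z)=\tau_T(z)+e(x_0)d(z)$, and we have to show $\tau_T(z)\geq-\deg(z)$.

Let $b$ be a trajectory of the model which parametrises $z$ by the time $t$ of $T$, and let $q$ be a period of $b$ after which its prongs are fixed. A regular periodic point of a pseudo-Anosov map has a transverse homoclinic point. Hence for all large $j$ there is a $qj$-periodic trajectory $b_j$, not contained in $z$, which follows $b$ inside one of its local quadrants, except during a time interval of bounded length on which it converges to a segment of the homoclinic trajectory. Consequently
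\begin{gather}
\nonumber
\wind\left((b_j-b)|_{[0,qj]}\right)=qj\,\frac{\tau_T(z)}{\deg(z)}+O(1).
\end{gather}
By (P) and Lemma \ref{L:pair} the left hand side is at least $-qj$. We let $j\to\infty$.
\newline
\newline
\underline{Step 4:} By Steps 2 and 3 it remains to prove $2s_0+\ell c\geq0$. If $c\leq0$, Lemma \ref{L:fixed} gives a model orbit $z\subset V$ with $d(z)=1$ and $\lk(x,z)<0$. Since $\deg(z)=N_0<N$, this contradicts (P). So $c>0$, which suffices if $s_0\geq0$.

Let $s_0=-1$ and suppose $c\leq1$. Lemma \ref{L:fixed} now gives a model orbit $z\subset V$ with $d(z)=1$ and $\lk(x,z)<k\leq N$. As a braid, $z$ is isotopic to $x_0$. By (P), (\ref{E:core}) and (\ref{E:frames}) there is a Hopf orbit whose linking number with $x$ is less than $N=\operatorname{ht}(x)$, which is impossible. So $c>1$. As $\ell c$ is an integer, $\ell c\geq\ell+1\geq2=-2s_0$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{T:main}]
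We first show by induction on $N$ that no closed orbit of height $N$ has a negative partner. Assume this for all smaller heights and consider the disc flow of any Hopf orbit $B$. Orbits of degree less than $N$ have no negative partner. An orbit of degree $N$ which has one must have height $N$, so it is quasipositive by Lemma \ref{L:QP}. By (\ref{E:frames}) it also satisfies $\tau=\rho-N>1-N$. Lemma \ref{L:partner} now shows that there is no such orbit. Since $B$ was arbitrary, and links positively with all other closed orbits, the induction is complete.

Now let $\A(x)=\A_{\min}(\lambda)$ and choose a Hopf orbit $B\neq x$ with $\lk(x,B)=\operatorname{ht}(x)=N$. By Lemma \ref{L:QP}, $x$ is quasipositive in the disc flow of $B$, say $e(x)=N-1+2g$. From (\ref{E:frames}) we obtain
\begin{gather}
\nonumber
\theta:=\tau(x)+e(x)=\rho(x)-1+2g>2g.
\end{gather}
If $\theta>1$, then Theorem \ref{T:descent} applies with $m=\max\{2g,1\}$ and yields
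\begin{gather}
\nonumber
\A(x)>\sum_{k=1}^l\A(\alpha_k)+j\A(B)\geq(l+j)\A_{\min}(\lambda)\geq\A_{\min}(\lambda),
\end{gather}
a contradiction. So $\theta\leq1$, which means $g=0$ and $\rho(x)\leq2$. Hence $\slk(x)=e(x)-N=-1$. Finally, $x$ is unknotted by Lemma \ref{L:norm}, whose hypothesis was verified in the proof of Lemma \ref{L:QP}.
\end{proof}

\subsection{Proofs of Corollaries \ref{C:cap} and \ref{C:mon}}
\begin{proof}[Proof of Corollary \ref{C:cap}]
By \cite{Edt24}, $c_Z(W)$ is the infimum of the actions of the Hopf orbits on $\partial W$. By Theorem \ref{T:main} this is $\A_{\min}(W)$. The second claim follows from $c\leq c_Z$.

The Hofer--Zehnder capacity of any star-shaped domain is at least $\A_{\min}$. Indeed, let $H$ be the $2$-homogeneous function which equals $1$ on the boundary. If $|f'|<\A_{\min}$, the Hamiltonian $f\circ H$ has no non-constant orbit of period at most $1$, and $f$ can be chosen constant near $0$ and $1$ with oscillation arbitrarily close to $\A_{\min}$. The values of the other capacities in the list are sums of actions of closed orbits, see \cite[Section 1.1]{Edt24}, and so are also at least $\A_{\min}$.
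\end{proof}
\begin{proof}[Proof of Corollary \ref{C:mon}]
By the previous proof, $\A_{\min}(W')\leq c_{HZ}(W')\leq c_{HZ}(W)=\A_{\min}(W)$. A dynamically convex form is tight and hence comes from a star-shaped domain, see \cite[Section 1]{Hry14}. The domain of $e^h\lambda$ lies in that of $e^{\max h}\lambda$, so $\A_{\min}(e^h\lambda)\leq e^{\max h}\A_{\min}(\lambda)$. Exchanging the roles of the two forms finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:descent}}
\label{SS33}
\begin{proof}[Proof of Theorem \ref{T:descent}]
We write $e_x:=e(x)$. For each large $S$ we construct an $N$-valued solution of Floer's equation
\begin{gather}
\label{E:Floer}
(\partial_s+i\partial_t)z=iX(z,t),\qquad (s,t)\in[0,\infty)\times\R/\Z,
\end{gather}
which converges to $x$ as $s\to\infty$ and is at a definite distance from $x$ at $s=S$. Constants denoted by $C$ do not depend on $S$.
\newline
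\newline
\underline{Step 1:} We adjust the coordinates near $x$ and extend the flow to $\CC\times\R/\Z$.

Since $\tau(x)$ exceeds the integer $m-e_x$, the linearised flow over one period turns every ray by more than $2\pi(m-e_x)$. Let $\vartheta=2\pi(m-e_x)+\kappa$, with $\kappa>0$, be the least of these angles. The linearised return map followed by the rotation through $-\vartheta$ fixes a ray and turns no ray backwards, so it is a shear or the identity. The linearised flow is therefore homotopic, with fixed endpoints, to a path which rotates uniformly through $\vartheta$ and performs this shear monotonically. The two paths differ by a contractible loop in $GL^+(2,\R)$. We realise this loop as the derivative along $x$ of a change of coordinates which preserves the discs, fixes $x$ and is supported near $x$. So we may assume:
\begin{gather}
\label{E:speed}
\text{the linearised flow along }x\text{ turns every vector with angular velocity at least }\vartheta/N.
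\end{gather}

Near $\partial T$ we can write $\lambda=\frac{a_0}{2\pi}d\phi+\beta\,d\phi-\gamma\,dt+dh$ with smooth functions $\beta,\gamma,h$ and $\beta=\gamma=0$ on $\partial T$. The first condition of Definition \ref{D:disc} gives $\gamma_r=\beta_r\,d\phi(X)$. Hence $\beta_r$ and $\gamma_r$ are positive for $r<1$ close to $1$, and they vanish for $r=1$. For $r\geq1$ close to $1$ we set $\beta(r):=-\beta(2-r)$ and $\gamma(r):=-\gamma(2-r)$, suppressing $\phi$ and $t$. We continue these functions smoothly such that $\beta_r>0$ for $r>1$ and $\gamma_r>0$ for $1<r<2$, and such that for $r\geq2$ the function $\gamma$ is constant and $\beta$ depends on $r$ only. We extend $h$ smoothly and define two $C^1$ extensions of $\lambda$ by
\begin{gather}
\nonumber
\lambda_0:=\frac{a_0}{2\pi}d\phi+dh,\qquad \lambda_1:=\lambda_0+\beta\,d\phi-\gamma\,dt\qquad\text{for }r\geq1.
\end{gather}
For $r>1$ we define $X$ by $\iota_{\partial_t+X}d\lambda_1=0$. Near $r=1$ this is the mirror image of the given field, so $X$ is Lipschitz. It vanishes for $r\geq2$, and $d\phi(X)>0$ for $1\leq r<2$. Both $d\lambda_0$ and $d\lambda_1$ annihilate $\partial_t+X$. On the planes $\{t=\text{const}\}$ both are non-negative, and $d\lambda_1$ is positive except at $r=1$.
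\newline
\newline
\underline{Step 2:} We span $x$ by a Riemann surface. Put $\xi=s+it$ and identify the half cylinder in (\ref{E:Floer}) with $\{|\zeta|\geq1\}\subset\CC$ through $\zeta=e^{2\pi\xi}$. As $x$ is quasipositive, there is a smooth family $(Q_\zeta)_{\zeta\in\CC}$ of monic polynomials of degree $N$, with roots in $D$, which has the following properties:
\begin{itemize}
\item for $s\geq0$ its roots are $x_1(t),\dots,x_N(t)$;
\item the roots are simple except at $e_x$ points $\zeta_k$ with $|\zeta_k|<1$;
\item near $\zeta_k$, $Q_\zeta(z)$ is the product of $(z-c_k)^2-(\zeta-\zeta_k)$ and a fixed polynomial whose roots are simple and different from $c_k$.
\end{itemize}
Let $U$ be a small open neighbourhood of the $\zeta_k$. The set $\Sigma:=\{(\zeta,q)\mid Q_\zeta(q)=0\}$ is an $N$-fold branched cover of the $\zeta$-plane, and we give it the pulled back complex structure. It has a single end, $[0,\infty)\times\R/N\Z$. Adding a point $\infty$, with local coordinate $e^{-2\pi\xi/N}$, gives a closed connected Riemann surface $\widehat\Sigma$. Its genus is $g$, because $\chi(\Sigma)=N-e_x$.

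On the cylindrical ends we identify a function $a$ with the $(0,1)$-form $\frac12a\,d\bar\xi$, so that $\bar\partial$ becomes $\partial_s+i\partial_t$. Using a partition of unity we choose a $(0,1)$-form $Y(z)$ on the $\zeta$-plane, depending on $z\in\CC$ and Lipschitz in all variables, such that
\begin{itemize}
\item $Y(z)=iX(z,t)$ for $s\geq0$;
\item $Y(z)=0$ if $|z|\geq2$ or $\zeta\in U$;
\item every local branch $q(\zeta)$ of the roots of $Q$ satisfies $\bar\partial q=Y(q)$.
\end{itemize}
\underline{Step 3:} We solve a linear problem on $\Sigma$. Fix a large constant $M$, at least $N$ times the Lipschitz constant of $Y$. Let $\mathcal K$ be the set of measurable $(0,1)$-forms $a$ on $\Sigma$ with $|a|\leq M$, with $a=0$ over $U$, and with
\begin{gather}
\label{E:K}
\int_0^N\operatorname{Re}a(s,t)\,dt\leq-2\pi m-\frac\kappa2\quad\text{for a.e. }s\geq S.
\end{gather}
This set is non-empty and convex, and it is compact and metrisable in the weak-$*$ topology. For $a\in\mathcal K$ we construct a solution $w\not\equiv0$ of $\bar\partial w=aw$.

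The function $\mathsf k(\xi):=\frac1N(1-e^{-2\pi\xi/N})^{-1}$ is a fundamental solution of $\partial_s+i\partial_t$ on $\R\times\R/N\Z$, and $\mathsf k-\frac1N\mathbf 1_{\{s>0\}}$ is integrable. So $f:=\mathsf k*(\mathbf 1_{\{s\geq0\}}a)$ satisfies, for $s\geq0$,
\begin{gather}
\label{E:f}
\bar\partial f=a,\qquad \left|f(s,t)-\frac1N\int_0^s\!\!\int_0^Na\right|\leq C.
\end{gather}
Let $\psi$ be a cut-off function on $\Sigma$ which is supported in $\{s>0\}$ and equals $1$ for $s\geq1$. The form $a-\bar\partial(\psi f)$ is bounded and vanishes for $s\geq1$. By the Hodge decomposition on $\widehat\Sigma$ it equals $\bar\partial\tilde f+\sigma$, where $\tilde f\in W^{1,4}(\widehat\Sigma)$ has mean zero and $\sigma$ is an antiholomorphic $1$-form.

Let $o\in\Sigma$ be the point $(s,t)=(S/2,0)$ of the end. Let $\mathcal L:=\mathcal O(m\infty-o)$ if $m\geq1$, and $\mathcal L:=\mathcal O$ if $m=0$, in which case $g=0$. In both cases $\deg\mathcal L>2g-2$. By the Riemann--Roch theorem the kernel of $\bar\partial-\sigma$ on sections of $\mathcal L$ has the same dimension for all $\sigma$, namely $m-g\geq1$ in the first case and $1$ in the second. These kernels form a vector bundle over the vector space of all $\sigma$. The base is contractible, so we can choose a non-zero element $F_\sigma$ of the kernel which depends continuously on $\sigma$. We regard $F_\sigma$ as a function with a pole of order at most $m$ at $\infty$ which, if $m\geq1$, vanishes at $o$.

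We let $w=w_a$ be the positive multiple of $e^{\psi f+\tilde f}F_\sigma$ with $\max_t|w(S,t)|=\epsilon$, where $\epsilon>0$ is fixed in Step 4. Then $\bar\partial w=aw$, and $w$ has finitely many zeros. The function $e^{-2\pi m\xi/N}e^{\tilde f}F_\sigma$ is holomorphic on $\{s>1\}\cup\{\infty\}$, so its maximum modulus on the circles $\{s=\text{const}\}$ does not increase with $s$. Together with (\ref{E:K}) and (\ref{E:f}) this gives
\begin{gather}
\label{E:decay}
|w(s,t)|\leq C\epsilon\,e^{-\kappa(s-S)/(2N)}\quad\text{for }s\geq S,
\end{gather}
with $C$ independent of $\epsilon$.

If $a_n\to a$ in $\mathcal K$, then $f_n\to f$ pointwise and, by equicontinuity, locally uniformly. Hence $\sigma_n\to\sigma$, and $\tilde f_n\to\tilde f$ weakly in $W^{1,4}$ and so uniformly. Thus $w_{a_n}\to w_a$ locally uniformly.
\newline
\newline
\underline{Step 4:} We solve the non-linear problem. Given $w=w_a$, let $P_\zeta$ be the monic polynomial of degree $N$ with
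\begin{gather}
\nonumber
P_\zeta(q)=w(\zeta,q)\quad\text{for all }(\zeta,q)\in\Sigma.
\end{gather}
Away from the $\zeta_k$ it is given by Lagrange interpolation. Over $U$ the function $w$ is holomorphic, so its divided difference at the two roots $c_k\pm\sqrt{\zeta-\zeta_k}$ is holomorphic in $\zeta$, and $P$ extends holomorphically across $\zeta_k$. The coefficients of $P$ are therefore in $W^{1,4}_{\mathrm{loc}}(\CC)$ and depend continuously on $a$.

Let $z_1,\dots,z_N$ be the roots of $P_\zeta$. Away from the zeros of $w$ we define
\begin{gather}
\nonumber
\Phi(a)(\zeta,q):=\sum_{k=1}^N\frac{Y(q)-Y(z_k)}{q-z_k}.
\end{gather}
Then $|\Phi(a)|\leq M$, and $\Phi(a)=0$ over $U$. For $s\geq S$, (\ref{E:decay}) allows us to number the roots such that $|z_k-x_k|\leq C\epsilon$. At the point $q=x_j(t)$ we have
\begin{gather}
\nonumber
-\operatorname{Re}\Phi(a)=\sum_{k=1}^N\operatorname{Im}\frac{X(x_j,t)-X(z_k,t)}{x_j-z_k}.
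\end{gather}
By (\ref{E:speed}) the term $k=j$ is at least $\vartheta/N-C\epsilon$. A term with $k\neq j$ equals $\frac{d}{dt}\arg(x_j-x_k)+O(\epsilon)$. Hence
\begin{gather}
\nonumber
\int_0^N\operatorname{Re}\Phi(a)\,dt\leq-\vartheta-2\pi e_x+C\epsilon=-2\pi m-\kappa+C\epsilon.
\end{gather}
We fix $\epsilon$, independently of $S$, so small that $\Phi(\mathcal K)\subset\mathcal K$. By dominated convergence $\Phi$ is continuous. By the Schauder--Tychonoff theorem it has a fixed point $a$.

For this $a$ we compare $\bar\partial w=(\bar\partial P)(q)+P'(q)Y(q)$ with $\bar\partial w=\Phi(a)P(q)$. We find that
\begin{gather}
\label{E:poly}
\bar\partial P(z)=-\sum_{k=1}^NY(z_k)\prod_{k'\neq k}(z-z_{k'})
\end{gather}
holds, for a.e.\ $\zeta$, at the $N$ roots of $Q_\zeta$. Both sides are polynomials of degree less than $N$, so (\ref{E:poly}) holds identically in $z$. In particular every simple root satisfies $\bar\partial z_k=Y(z_k)$, which for $s\geq0$ is (\ref{E:Floer}).
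\newline
\newline
\underline{Step 5:} We collect three properties of the roots.

First, (\ref{E:poly}) and the Lipschitz bound on $Y$ imply that the discriminant $\Delta$ of $P$ satisfies $|\bar\partial\Delta|\leq C|\Delta|$. It does not vanish for $s\geq S$. By the similarity principle it has only finitely many zeros, which we call branch points. Elsewhere the roots are locally of class $C^1$.

Second, $\max_k|z_k|$ is continuous, is subharmonic where it exceeds $2$, and is less than $2$ for $s\geq S$. So all roots satisfy $|z_k|\leq2$. By (\ref{E:poly}), $P$ is then H\"older continuous on $\{s\geq1\}$, uniformly in $S$.

Third, let $y\neq x$ be an orbit. Its strands solve (\ref{E:Floer}), so the resultant $\mathcal R(s,t):=\prod_kP(y_k(t))$ satisfies $|\bar\partial\mathcal R|\leq C|\mathcal R|$ and does not vanish for large $s$. Its zeros are thus isolated and have positive degree. Writing $P^s$ for the closed braid formed by the roots at height $s$, we obtain
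\begin{gather}
\label{E:mono}
\lk(P^s,y)=\wind(\mathcal R(s,\cdot))\leq\lk(x,y)\quad\text{whenever }s>0\text{ and }P^s\cap y=\emptyset.
\end{gather}
\underline{Step 6:} We estimate the action. Let $E(s):=\int_0^1\sum_k|\partial_sz_k|^2dt$. For a $C^1$ one-form $\mu$ on $\CC\times\R/\Z$ let $\mu[s]:=\int_{P^s}\mu$. Since $\partial_tz_k=X+i\partial_sz_k$, Stokes' theorem gives
\begin{gather}
\label{E:Stokes}
\frac{d}{ds}\mu[s]=\int_0^1\sum_kd\mu(\partial_sz_k,\partial_t+X+i\partial_sz_k)\,dt,\qquad |\mu[s]|\leq C\sup_{r\leq2}|\mu|\left(1+\sqrt{E(s)}\right).
\end{gather}
The branch points do not contribute. Indeed, the roots are continuous, so the rescaled interior estimate for (\ref{E:Floer}) gives $|\nabla z_k|=o(1/\delta)$ at distance $\delta$ from a branch point. The boundary terms on small circles therefore tend to zero.

For $\mu=\frac12r^2d\phi$ the derivative in (\ref{E:Stokes}) is at least $\frac12E-C$. This shows that $E$ is locally integrable, also across the heights of the branch points. Multiplying by the square of a cut-off function and integrating by parts, we get
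\begin{gather}
\label{E:energy}
\int_{s_*-1}^{s_*+1}E\,ds\leq C\quad\text{for all }s_*\geq2.
\end{gather}

By Step 1 and (\ref{E:Stokes}), $\lambda_0[s]$ and $\lambda_1[s]$ are non-decreasing. By (\ref{E:decay}) and interior estimates both tend to $\A(x)$ as $s\to\infty$. Since $\max_t|w(S,t)|=\epsilon$ and $P$ is uniformly H\"older continuous, the $L^2$-distance between $P^S$ and $x$ is at least some $\delta_0>0$ independent of $S$. By (\ref{E:decay}) the distance is at most $\delta_0/2$ at the height $S+L$, with $L$ independent of $S$. Hence $\int_S^{S+L}E\,ds\geq\delta_0^2/(4L)$. At these heights the roots are near $x$, where $d\lambda$ is a positive area form. Using also (\ref{E:energy}), we find $\hbar>0$ independent of $S$ such that
\begin{gather}
\label{E:gap}
\lambda_0[s]\leq\A(x)-\hbar,\qquad -C\leq\lambda_1[s]\leq\A(x)\qquad\text{for }3\leq s\leq S.
\end{gather}

We also have to control $E$ near $r=1$, where $d\lambda_1$ degenerates. Let $\Omega(\phi,t)$ be the value of $d\phi(X)$ at $r=1$, and let $\chi\in C_c^\infty(-1,1)$ with $\chi'(0)=1$. For $0<\eta<\frac12$ set
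\begin{gather}
\nonumber
\mu:=\eta\,\chi\left(\frac{r-1}{\eta}\right)(d\phi-\Omega\,dt).
\end{gather}
On its support $|dr(X)|+|d\phi(X)-\Omega|\leq C\eta$, so $|\mu|+|\iota_{\partial_t+X}d\mu|\leq C\eta$. On the planes, $d\mu$ has density $1$ at $r=1$. So there is $K_\eta$ such that $K_\eta d\lambda_1+d\mu$ has density at least $\frac12$ for $r\leq2$. Then (\ref{E:Stokes}) gives $\frac12E\leq\frac{d}{ds}\left(K_\eta\lambda_1[s]+\mu[s]\right)+C\eta\sqrt E$. We integrate this against a cut-off function and use (\ref{E:energy}) to obtain
\begin{gather}
\label{E:small}
\int_{s_*-1/2}^{s_*+1/2}E\,ds\leq2K_\eta\left(\lambda_1[s_*+1]-\lambda_1[s_*-1]\right)+C\eta\quad\text{for all }s_*\geq2,
\end{gather}
with $C$ independent of $\eta$.
\newline
\newline
\underline{Step 7:} We let $S=S_n\to\infty$. Call a sequence $s_n\in[4,S_n-1]$ \textit{quiet} if $\lambda_1[s_n+1]-\lambda_1[s_n-1]\to0$. By (\ref{E:gap}) and monotonicity there are quiet sequences in $[4,S_n/4]$ and in $[3S_n/4,S_n-1]$.

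Given a quiet sequence, (\ref{E:small}) provides heights $s_n'$ without branch points such that $s_n'-s_n\to0$ and $E(s_n')\to0$. The strands of $P^{s_n'}$ are bounded and satisfy $\partial_tz_k-X\to0$ in $L^2$. A subsequence thus converges in $W^{1,2}$ to a union of closed trajectories of $\partial_t+X$ of total degree $N$. Let $\alpha_1,\dots,\alpha_l$ be the orbits in $\{r<1\}$ which occur, repeated according to multiplicity. The remaining trajectories lie in $\{1\leq r\leq2\}$ and together make $j\geq0$ turns around the origin. Their total $\lambda_0$-action is $ja_0$, and their total linking number with an orbit $y$ is $j\deg(y)$. So (\ref{E:descent}) follows from (\ref{E:gap}) and (\ref{E:mono}).

Finally let $m\geq1$, and suppose that $l=j=0$ for both of the above quiet sequences, along a common subsequence. Since $d\phi(X)>0$ for $1\leq r<2$, both limits consist of $N$ constant trajectories on $\{r=2\}$, and so they have the same $\lambda_1$-action. By monotonicity $s_n=S_n/2$ is then quiet as well. But $w(o)=0$ means that $P^{S_n/2}$ meets $x$. By the uniform H\"older continuity of $P$, the limit belonging to this third sequence meets $x$ too, and therefore has $l\geq1$.
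\end{proof}

\appendix
\section{Fixed points with small linking number}
\label{SA}
In Step 2 of the proof of Lemma \ref{L:QP} we may collapse each hole to a point and the outer boundary circle to a point $\infty$. This produces the following situation. The isotopy is given by the coordinates on $V$, and a fixed point is a model orbit with $d=1$.
\begin{lem}
\label{L:fixed}
Let $f$ be a pseudo-Anosov homeomorphism of $S^2=\CC\cup\{\infty\}$ whose marked points are the fixed point $\infty$ and one periodic orbit $x$ of period $k\geq2$. Fix an isotopy of $\CC$ from the identity to $f$, and let $c$ be the resulting counterclockwise rotation number of the prongs at $\infty$. If $c\leq j$ for some $j\in\Z$, then $f$ has a fixed point $b\in\CC$ with $\lk(x,b)<jk$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{L:fixed}]
Adding $-j$ full turns to the isotopy reduces the claim to $j=0$.

The map $f$ has finitely many fixed points and preserves a finite measure of full support. Let $F\ni\infty$ be a maximal set of fixed points such that the isotopy is homotopic, among isotopies of $\CC$, to one which fixes $F$ pointwise. We use this isotopy from now on. By Brouwer's theorem $F\neq\{\infty\}$, and by maximality no other fixed point has a contractible trajectory in $S^2\setminus F$.

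By Le Calvez' theorem \cite{LC05} there is an oriented topological foliation of $S^2\setminus F$ such that every trajectory of the isotopy is homotopic in $S^2\setminus F$, with fixed endpoints, to a positively transverse path. Because of the invariant measure the foliation is gradient-like, so every leaf runs from one point of $F$ to a different one \cite[Section 10]{LC05}. We orient the leaves such that a counterclockwise circle is positively transverse to the rays leaving its centre. The transverse loop of $x$ then meets a leaf from $b'$ to $b$ exactly $\lk(x,b')-\lk(x,b)$ times, where $\lk(x,\infty):=0$. Let $\tilde f$ be the lift of $f$ to the universal cover of $S^2\setminus F$ given by the isotopy.
\newline
\newline
\underline{Step 1:} Some leaf starts at $\infty$. Otherwise $\infty$ is a sink, by the Poincar\'e--Bendixson theorem. On a lift of its basin the leaves are then parametrised by a continuous real function $\omega$ which increases counterclockwise, and $\omega\circ\tilde f>\omega$ near $\infty$.

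Choose $n$ such that $f^n$ fixes the prongs at $\infty$. Let $G$ be $\tilde f^n$ followed by $-nc\geq0$ counterclockwise deck turns. Then $G$ preserves each lifted prong, and still $\omega\circ G>\omega$ near $\infty$. Consider a lifted sector with an unstable prong $W^u$ on its clockwise side and a stable prong $W^s$ on its counterclockwise side, both truncated near $\infty$. In this sector $G$ is conjugate to a quadrant of a linear saddle. So for any $p\in W^s$ and $q\in W^u$ there are orbit segments in the sector which start arbitrarily near $G(p)$ and end arbitrarily near $G^{-1}(q)$. Hence
\begin{gather}
\nonumber
\omega(p)<\omega(G(p))\leq\omega(G^{-1}(q))<\omega(q).
\end{gather}
The leaf $\{\omega=\sup_{W^s}\omega\}$ thus has $W^s$ on its clockwise side and $W^u$ on its counterclockwise side. This contradicts the order of the two prongs.
\newline
\newline
\underline{Step 2:} Let $\Gamma$ be a leaf from $\infty$ to some $b\in F$. Then $\lk(x,b)\leq0$. Suppose that equality holds, so that the transverse loop of $x$ does not meet $\Gamma$.

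A lift $\tilde\Gamma$ is a properly embedded line, and $\tilde f$ maps its closed positive side into its open positive side. The closed strip between $\tilde\Gamma$ and $\tilde f(\tilde\Gamma)$ contains no lift of a point of $x$, because the transverse path ending at such a point would meet $\tilde\Gamma$. Trajectories of points of $\Gamma$ near $b$ or $\infty$ stay near $b$ or $\infty$ respectively, and their lifts contain arcs which cross the strip. The quadrilateral cut out by two such arcs shows that $\Gamma$ and $f(\Gamma)$ are properly homotopic as arcs from $\infty$ to $b$ in $\CC\setminus(x\cup\{b\})$.

But $f$ remains pseudo-Anosov when $b$ is added to the marked points, and so it preserves no homotopy class of arcs between distinct marked points. Therefore $\lk(x,b)<0$.
\end{proof}

\end{document}
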